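\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\mathrm i}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\GE}{(\mathtt G)}
\newcommand{\AN}{(\mathtt A)}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Sharp stability times for the 1d NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
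We determine how long solutions of size $\delta=e^{-L}$ stay small for the nonlinear Schr\"odinger equation on the circle with a random convolution potential. For every translation invariant analytic nonlinearity of order $2d+1$ and almost every potential, the stability time satisfies $\log T\sim\frac{2d\theta}{1-\theta}L^2/\log L$ in the Gevrey class of exponent $\theta$, and $\log T\asymp L^2$ in the analytic class. The upper bounds come from orbits whose norm grows from $\delta$ to $1/\delta$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{NLS}
\im u_t+u_{xx}-V*u+f(x,|u|^2)u=0,\qquad x\in\mathbb R/2\pi\Z ,
\end{equation}
in the setting of Biasco, Massetti and Procesi \cite{BMP}. Here $(V*u)_j=V_ju_j$ on the Fourier side, and $|V_j|\le\frac12\jap j^{-q}$, where $\jap j:=\max\{1,|j|\}$ and $q\ge0$ is fixed. The linear frequencies are $\omega_j=j^2+V_j$. ``Almost every $V$'' refers to the law for which the $V_j$ are independent and uniform in these intervals. The function $f$ is real and, for some $\mathtt a,R>0$ and $d\geq1$,
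\begin{equation}\label{f}
f(x,y)=\sum_{n\ge d}f^{(n)}(x)y^n,\quad f^{(d)}\not\equiv0,\quad
\sum_{n\ge d}R^n\Big(\sum_{j\in\Z}|f^{(n)}_j|^2e^{2\mathtt a|j|}\Big)^{1/2}<\infty .
\end{equation}
The phase space $\mathtt h_w$ is defined by the norm
\[
|u|_w^2:=\sum_{j\in\Z}w_j^2|u_j|^2,\qquad w_j:=\jap j^pe^{a|j|+s\jap j^\theta},
\]
with $p>1/2$, $0<\theta<1$, $s\ge0$ and $0\le a<\mathtt a$. We distinguish two cases:

$\GE$ (Gevrey case) $a=0$ and $s>0$; we set $\nu:=\theta$.

$\AN$ (analytic case) $a>0$; we set $\nu:=1$.

\noindent Since $\mathtt h_w$ is an algebra, \eqref{NLS} is locally well posed near its origin.

\begin{defn}
The \emph{stability time} $T(\delta)$ is the supremum of the $T$ such that every solution with $|u(0)|_w\le\delta$ exists and satisfies $|u(t)|_w\le2\delta$ for $|t|\le T$. Throughout, $L:=\log(1/\delta)$.
\end{defn}

Faou and Gr\'ebert \cite{FG} controlled analytic solutions, in a strip of half the initial width, for times $\exp(cL^{1+\beta})$ with any $\beta<1$. In \cite[Theorem 1.3]{BMP} it is proved, with no loss of regularity, that $\log T(\delta)\gtrsim L^{1+\theta/4}$ if $\omega$ lies in Bourgain's Diophantine set \cite{Bo05}
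\[
\mathtt D_{\gamma,q}:=\Big\{\omega:\ |\omega\cdot k|>\gamma\prod_{j}\big(1+k_j^2\jap j^{2+q}\big)^{-1}\ \ \forall k\in\Z^\Z,\ 0<|k|<\infty\Big\}.
\]
The longer time $\exp(cL^2/\log L)$ appears in \cite{BFG} for lattices and in \cite{Bo04} for analytic data, and it has been regarded as the optimal one for PDEs (see \cite{BG,BCGW}). It was reached in \cite{BG} for Sobolev data and potentials constant on dyadic blocks, and in \cite{BCGW} for most Gevrey data of the Schr\"odinger--Poisson equation.

The closest work is that of Yu and Li \cite{YL}. They obtain $\log T\ge cL^2/\log L$ for \eqref{NLS} in Gevrey spaces, for some $c>0$ and almost every \emph{even} potential. They also show that this scale is attained, along a sequence $\delta_n\to0$, by a nonlocal equation whose frequencies and nonlinearity are built for that purpose. We know of no earlier upper bound on $T(\delta)$ for \eqref{NLS} itself with a typical potential.

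\subsection{The stability results}

\begin{thm}[Stability]\label{stab}
Let $f$ satisfy \eqref{f}. For almost every $V$, as $\delta\to0$,
\[
\GE\quad\log T(\delta)\ge\Big(\frac{2d\theta}{1-\theta}-o(1)\Big)\frac{L^2}{\log L},
\qquad\qquad\AN\quad\log T(\delta)\ge cL^2,
\]
with $c>0$ independent of $V$. Moreover, in both cases and for every $\omega\in\mathtt D_{\gamma,q}$,
\[
\log T(\delta)\ge\Big(\frac{2d\nu}{2+q}-o(1)\Big)\frac{L^2}{\log L}.
\]
\end{thm}

\begin{thm}[Instability]\label{inst}
Let $f$ satisfy \eqref{f} and be independent of $x$. For almost every $V$ and every small enough $\delta$, there are a solution of \eqref{NLS} and a time $T_*$ such that $|u(0)|_w\le\delta$, $|u(T_*)|_w\in[1/\delta,+\infty]$ and
\[
\GE\quad\log T_*\le\Big(\frac{2d\theta}{1-\theta}+o(1)\Big)\frac{L^2}{\log L},
\qquad\qquad\AN\quad\log T_*\le CL^2 .
\]
\end{thm}

\begin{cor}[The stability time]\label{main}
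If $f$ is independent of $x$, then for almost every $V$ the origin is Lyapunov unstable in $\mathtt h_w$, and
\[
\GE\quad\lim_{\delta\to0}\frac{\log L}{L^2}\,\log T(\delta)=\frac{2d\theta}{1-\theta},
\qquad\qquad\AN\quad\log T(\delta)\asymp L^2 .
\]
\end{cor}

\begin{rmk}
1. The cubic NLS is the case $d=1$, with either sign. The Gevrey limit does not depend on $s$, $p$ or $q$. It depends on $f$ only through $d$.

2. Thus $\exp(cL^2/\log L)$ is the true scale for Gevrey data, but it is \emph{not} optimal for analytic data. The longer analytic time holds with no loss in the width of the strip.

3. The last statement of Theorem \ref{stab} improves the time in \cite[Theorem 1.3]{BMP} under the same arithmetic hypothesis. It also allows the purely analytic weight $s=0$, excluded there. Unlike \cite{BMP}, we do not compute the smallness thresholds.

4. We do not determine the constant in case $\AN$, and we prove no upper bound when $f$ depends on $x$.
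\end{rmk}

\subsection{About the proofs}

The constant can be guessed as follows. There are about $(J/n)^n$ monomials of degree $n$ in the modes $|j|\le J$, and their weights matter less than $\delta^n$ as long as $J\ll L^{1/\nu}$. One of their divisors falls below the nonlinear frequency shift $\delta^{2d}$ when $(J/n)^n\approx\delta^{-2d}$. That resonance acts in time $\delta^{-n}$.

To reach this time from below we use two normal forms. A short one removes the harmonics of low order. The Hamiltonian is then of size $\delta^{2d}$ in a norm which gives a harmonic $k$ the weight $\delta^{-(1-o(1))|k|}$. In this norm, divisors down to almost $\delta^{2d}$ do not affect the leading constant. Norms on the Taylor coefficients are used in \cite{FG,YL}, and the weight on the momentum is taken from \cite{BMP}. Exponential weights on harmonics are classical \cite{Po}, and counting the action factors separately goes back to \cite{Bo00}.

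For the upper bound we find, by a second moment argument, a resonance involving many moderate modes and two very high ones. The moderate modes act as a quasi-periodic potential which moves the content of one high mode to the other, in the spirit of the linear examples of \cite{Bo99}. The main difficulty is to bound the coupling coefficient from below, since its degree tends to infinity with $L$. We do this through a chain of poles of the coefficient as a function of $V$.

\section{Functional setting and symplectic structure}

\subsection{Spaces of Hamiltonians}
Equation \eqref{NLS} reads $\dot u=X_H(u)$, where $(X_H)_j:=-\im\partial_{\bar u_j}H$ and
\[
H=D_\omega+P_f,\qquad D_\omega:=\sum_j\omega_j|u_j|^2,\qquad P_f:=-\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^{|u(x)|^2}f(x,y)\,dy\,dx .
\]
We write $\ad_PF=\{P,F\}$ for the derivative of $F$ along $X_P$. Our perturbations are series
\[
P=\sum_{n\ge2}\ \sum_{\mathbf i,\mathbf j\in\Z^n}P_{\mathbf i,\mathbf j}\,u_{i_1}\cdots u_{i_n}\bar u_{j_1}\cdots\bar u_{j_n},
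\]
with coefficients symmetric in $\mathbf i$ and in $\mathbf j$. The \emph{harmonic} of a monomial $u^\alpha\bar u^\beta$ is $k=\alpha-\beta$. Thus harmonics are finitely supported integer vectors with $\sum k_j=0$. We set $|k|:=\sum|k_j|$ and $\pi(k):=\sum jk_j$. Monomials with $k=0$ depend only on the actions $I_j=|u_j|^2$.

Fix $\sigma\in(a,\mathtt a)$. For $r>0$ and $\lambda\ge1$ let
\[
[P]_{n,\lambda}:=\sum_{m\in\Z}e^{\sigma|m|}\sup_{\mathbf i,\mathbf j\in\Z^n:\ \pi(k)=m}\lambda^{|k|}|P_{\mathbf i,\mathbf j}|,
\qquad\|P\|_{r,\lambda}:=\sum_{n\ge2}n\,r^{2n-2}[P]_{n,\lambda},
\]
where $k$ is the harmonic of $(\mathbf i,\mathbf j)$. We omit $\lambda$ when it equals $1$. Discarding harmonics does not increase these norms. By \eqref{f}, and since $|k|\le2n$,
\begin{equation}\label{elem}
\|P_f\|_r\le Cr^{2d}\quad(r^2\le R),\qquad\quad\|P\|_r\le\|P\|_{r,\lambda}\le\lambda^2\|P\|_{r\lambda}.
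\end{equation}
If all monomials of $P$ have degree at least $m$, then $\|P\|_{r'}\le(r'/r)^{m-2}\|P\|_r$ for $r'\le r$.

\begin{defn}
Let $\cN$ be the set of harmonics $k\ne0$ with $|\sum k_jj^2|\le|k|$. Let $m_1\ge m_2\ge\dots\ge m_{|k|}$ list the numbers $|j|$, each repeated $|k_j|$ times. The \emph{height} of $k$ is
\[
h(k):=|\pi(k)|+\sum_{l\ge3}m_l^\nu .
\]
\end{defn}
If $k\ne0$ and $k\notin\cN$, then $|\omega\cdot k|\ge|k|/2\ge1$.

\subsection{Vector fields and Poisson brackets}
The next two lemmas are proved in Appendix \ref{appA}.

\begin{lemma}\label{vf}
There are $C_0\ge1$ and $c_0>0$ with the following properties. For $P$ homogeneous of degree $2n$, the $(2n-1)$-linear map on $\mathtt h_w$ defining $X_P$, with its coefficients replaced by their moduli, has norm at most $\frac12C_0^{2n-2}[P]_n$. Hence, for any $P$,
\[
|X_P(u)|_w\le\|P\|_{C_0|u|_w}|u|_w,\qquad\|dX_P(u)\|\le\|P\|_{C_0|u|_w}.
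\]
If all harmonics of $P$ lie in $\cN$ and have height at least $E$, these bounds gain a factor $e^{-c_0E}$. The same constants work for the parameters $(\vartheta a,\vartheta s)$, $\vartheta\in[\frac12,1]$.
\end{lemma}

\begin{lemma}\label{br}
For $\varsigma>0$ and $m\ge1$,
$\ \|\ad_S^mP\|_{re^{-\varsigma},\lambda}\le m!\,(2\|S\|_{r,\lambda}/\varsigma)^m\|P\|_{r,\lambda}$.
\end{lemma}

\section{Small divisors}

For $1\le n\le L$ set $\cN_L(n):=\{k\in\cN:\ |k|\le n,\ h(k)\le L^2\}$.

\begin{lemma}\label{count}
{\rm(i)} Every $k\in\cN$ satisfies $m_1\le|k|+|\pi(k)|+\sum_{l\ge3}m_l^2$. In particular $m_1\le L^C$ on $\cN_L(n)$.

{\rm(ii)} $\#\cN_L(n)\le L^C\big(CL^{2/\nu}n^{-1-1/\nu}\big)^n$.

{\rm(iii)} If $\omega\in\mathtt D_{\gamma,q}$, then $|\omega\cdot k|\ge\gamma L^{-C}(CL^2/n)^{-n(2+q)/\nu}$ on $\cN_L(n)$.
\end{lemma}
The proof is in Appendix \ref{appB}.

\begin{lemma}\label{div}
Let $0<\eta<1$. For all large $L$,
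\begin{equation}\label{NR}
|\omega\cdot k|\ge e^{-L^{2/3}}\ \text{ on }\cN_L(\sqrt L),\qquad|\omega\cdot k|\ge L^4\delta^{2d}\ \text{ on }\cN_L(\mathtt n),
\end{equation}
in each of the following situations:

{\rm(1)} in case $\GE$, for almost every $V$, with $\mathtt n=(1-\eta)\frac{2d\theta}{1-\theta}L/\log L$;

{\rm(2)} in case $\AN$, for almost every $V$, with $\mathtt n=cL$ and $c>0$ small;

{\rm(3)} for $\omega\in\mathtt D_{\gamma,q}$, with $\mathtt n=(1-\eta)\frac{2d\nu}{2+q}L/\log L$.
\end{lemma}
\begin{proof}
Item (3) follows from Lemma \ref{count}(iii). For $k\in\cN_L(n)$ some $V_j$ with $k_j\ne0$ has density at most $L^C$, so $\mathbb P(|\omega\cdot k|<\kappa)\le L^C\kappa$. By Lemma \ref{count}(ii),
\[
\#\cN_L(\sqrt L)\le e^{C\sqrt L\log L},\qquad
\#\cN_L(\mathtt n)\le\begin{cases}\delta^{-2d(1-\eta+o(1))}&\text{in (1)},\\ L^C(C/c^2)^{cL}\le\delta^{-1}&\text{in (2)}.\end{cases}
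\]
By Borel--Cantelli, \eqref{NR} holds almost surely for all large integers $L$, even with both right-hand sides multiplied by $L$. Passing from $L$ to $\lceil L\rceil$ gives the claim.
\end{proof}

\section{Abstract Birkhoff normal form}

\begin{prop}\label{NF}
Let $\cG=-\cG$ be a set of harmonics on which $|\omega\cdot k|\ge\kappa$, and let $\Pi$ be the projection on these harmonics. Let $\ell\geq1$ be an integer, and let $P$ be real, with no terms of degree below $2d+2$, and
\[
\epsilon:=\|P\|_{2r,\lambda}\le\frac\kappa{50\ell}.
\]
Then a symplectic map $\Psi$ conjugates $D_\omega+P$ to $(D_\omega+P)\circ\Psi=D_\omega+P'$, where:

{\rm(i)} $\|P'\|_{r,\lambda}\le2\epsilon$ and $\|\Pi P'\|_{r,\lambda}\le2^{-\ell}\epsilon$;

{\rm(ii)} $\Pi P'$ has no terms of degree $\le2\ell+2$, and $P'-(P-\Pi P)$ has no terms of degree $\le2d+2$;

{\rm(iii)} for $|u|_w\le r/2C_0$ one has $|\Psi^{\pm1}(u)-u|_w\le|u|_w/\ell$ and $\|d\Psi^{\pm1}(u)\|\le2$.

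\noindent If $P$ preserves momentum, so do $\Psi$ and $P'$. The series $P'$ is also defined for complex $\omega$; it then satisfies {\rm(i)} and {\rm(ii)}, and its coefficients are holomorphic in $\omega$.
\end{prop}
\begin{proof}
Set $P_0=P$, $\varsigma=(\log2)/\ell$ and $\|\cdot\|_i=\|\cdot\|_{2re^{-i\varsigma},\lambda}$. Assume that $\|\Pi P_i\|_i\le2^{-i}\epsilon$ and $\|P_i\|_i\le(2-2^{-i})\epsilon$. Define $S_i$ by multiplying the coefficients of $\Pi P_i$ by $\im/(\omega\cdot k)$. Then $\{S_i,D_\omega\}=-\Pi P_i$, and $e^{\ad_{S_i}}(D_\omega+P_i)=D_\omega+P_{i+1}$ with
\[
P_{i+1}=P_i-\Pi P_i+\sum_{m\ge1}\ad_{S_i}^m\Big(\frac{P_i}{m!}-\frac{\Pi P_i}{(m+1)!}\Big).
\]
We have $y:=2\|S_i\|_i/\varsigma\le2\|\Pi P_i\|_i/(\kappa\varsigma)\le\frac12$. By Lemma \ref{br}, the $\|\cdot\|_{i+1}$ norm of the sum is at most $8y\epsilon\le\frac12\|\Pi P_i\|_i$. This closes the induction, and we take $P'=P_\ell$. The minimal degree of $\Pi P_i$ rises by at least $2$ at each step, which gives (ii).

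Let $\Psi$ be the composition of the time one flows of $S_0,\dots,S_{\ell-1}$. Since $\sum\|S_i\|_r\le2\epsilon/\kappa\le1/(25\ell)$, Lemma \ref{vf} and Gronwall's inequality give (iii). The last assertions are clear from the formulas.
\end{proof}

Although $X_{D_\omega}$ is unbounded, $\Psi^{\pm1}$ transform solutions, with or without a forcing term, by the usual rule. Indeed, let $U_t$ be the linear flow, which is isometric. For a solution $u$, the curve $U_{-t}u(t)$ is $C^1$ in $\mathtt h_w$. The field $X_{S_i\circ U_t}$ is $C^1$ in $(t,u)$, because $\{D_\omega,S_i\}=\Pi P_i$ has finite norm. So the chain rule applies in the rotating frame.

From now on $\ell:=\lceil L^3\rceil$.

\section{Proof of Theorem \ref{stab}}

By Lemma \ref{div}, it suffices to show that \eqref{NR} implies
\begin{equation}\label{goal}
T(\delta)\ge c\min\{e^{c_0L^2},\lambda^{\mathtt n}\},\qquad\text{where }\ \rho:=e^{-L^{2/3}},\quad\lambda:=\rho^2/\delta .
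\end{equation}
Indeed $\log\lambda=(1-o(1))L$, and $\eta$ can be sent to $0$ along a sequence.

\smallskip\noindent\emph{First normal form.} Apply Proposition \ref{NF} to $P_f$ with the norm $\|\cdot\|_{2\rho}$, with $\kappa=\rho$ and $\cG=\{|\omega\cdot k|\ge\rho\}$. This is allowed by \eqref{elem}. We obtain $\Psi_1$ and a perturbation $Z_1+Y_1+R_1$ whose norm $\|\cdot\|_\rho$ is at most $C\rho^{2d}$. The three terms contain the harmonics $k=0$, $|k|>\sqrt L$ and $0<|k|\le\sqrt L$, respectively.

By \eqref{NR}, a harmonic of $R_1$ either lies in $\cG$, or lies in $\cN$ and has height greater than $L^2$. Hence
\begin{equation}\label{R1}
|X_{R_1}(v)|_w\le\delta e^{-c_0L^2}\qquad\text{for }|v|_w\le4\delta .
\end{equation}

\noindent\emph{Second normal form.} Let $r=8C_0\delta$. Since $Z_1$ has only the harmonic $0$,
\[
\|Z_1\|_{2r,\lambda}=\|Z_1\|_{2r}\le(2r/\rho)^{2d}\|Z_1\|_\rho\le C\delta^{2d}.
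\]
The monomials of $Y_1$ have degree greater than $\sqrt L$, so by \eqref{elem}
\[
\|Y_1\|_{2r,\lambda}\le\lambda^2\|Y_1\|_{16C_0\rho^2}\le\delta^{-2}(16C_0\rho)^{\sqrt L-2}\le\delta^{2d}.
\]
We can therefore apply Proposition \ref{NF} to $Z_1+Y_1$, with these $r,\lambda$, with $\kappa=L^4\delta^{2d}$ and $\cG=\{|\omega\cdot k|\ge\kappa\}$. We obtain $\Psi_2$ and $Z_2+R_2$, where $Z_2$ is the part with $k=0$ and $\|R_2\|_{r,\lambda}\le1$.

By \eqref{NR}, a harmonic of $R_2$ lies in $\cG$, or lies in $\cN$ and has height greater than $L^2$, or has $|k|>\mathtt n$. The terms of the last kind have norm $\|\cdot\|_r$ at most $\lambda^{-\mathtt n}$. Hence
\begin{equation}\label{R2}
|X_{R_2}(v)|_w\le C\delta\,(e^{-c_0L^2}+\lambda^{-\mathtt n})\qquad\text{for }|v|_w\le4\delta .
\end{equation}

\noindent\emph{Conclusion.} As long as $|u(t)|_w\le2\delta$, the curve $v=\Psi_2^{-1}\Psi_1^{-1}(u)$ solves
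\[
\dot v=X_{D_\omega+Z_2+R_2}(v)+d\Psi_2^{-1}X_{R_1}(\Psi_1^{-1}u).
\]
The field of $D_\omega+Z_2$ preserves every $|v_j|$. By \eqref{R1} and \eqref{R2}, $|v|_w$ varies at speed at most $C\delta(e^{-c_0L^2}+\lambda^{-\mathtt n})$. Since $|v|_w=(1+o(1))|u|_w$, \eqref{goal} follows.\qed

\section{Proof of Theorem \ref{inst}}

Now $f$ is independent of $x$, so all harmonics satisfy $\pi(k)=0$. We write $f_d$ for the constant $f^{(d)}\ne0$. Fix $0<\eta<1$. Let $B\ge3$ be a constant depending only on the weight, to be chosen in Section \ref{escape}. In case $\GE$ let $M:=\lceil L^{1/\theta-1}\rceil$. In case $\AN$ let $M$ be a large constant. Let $N$ be the least multiple of $d$ with $N\ge(1+\eta)dL/\log M$, and put
\begin{gather*}
J:=NM,\qquad J_0:=\lceil J/\log L\rceil,\qquad\Lambda:=\lceil N^{2/3}\rceil,\qquad Q:=\lceil10N^{1/\nu}J\rceil,\\
\kappa:=e^{-(B+4)N},\qquad G:=3(B+4)N^2,\qquad\cE:=N(L+J^\nu).
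\end{gather*}
In case $\AN$ we choose $M$ so large that, for large $L$,
\begin{equation}\label{kappa}
\kappa\ge\delta^{1/10},\qquad\text{and hence}\qquad G\le\tfrac3{10}NL .
\end{equation}
In case $\GE$ this is automatic, and $J^\theta=o(L)$. In both cases $N$ and $J^\nu$ are $L^{1+o(1)}$, while $Q^\nu=L^{2+o(1)}$, $N\le CL$ and $\cE=O(L^2)$. Constants $c,C$ do not depend on $B$ or $M$, and $L$ is large in terms of all the constants.

\subsection{A family of resonances}
Let $\mathcal I_l:=(2J-lM,\,2J-(l-1)M]$. A \emph{candidate} is a choice of integers
\[
j\in(J_0,2J_0],\qquad\xi_l\in\mathcal I_l\ \ (2\le l\le N-\Lambda),\qquad\zeta_l\in\mathcal I_l\ \ (2\le l\le N-1).
\]
The number of candidates is
\begin{equation}\label{number}
\mathcal M=J_0M^{2N-\Lambda-3}\ge\delta^{-2d(1+\eta)+o(1)} .
\end{equation}
We set $\xi_l:=j$ for $N-\Lambda<l\le N$. We now complete each candidate by five large indices, in a fixed deterministic way.

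Let $N':=N/d-1$. The numbers $\sum_{l>di+1}\xi_l+\sum_{l>di}\zeta_l$, for $1\le i\le N'$, differ from each other by at least $2$. So we can choose $\Delta\in\{\lceil QL^{-1/4}\rceil,\lceil QL^{-1/4}\rceil+1\}$ different from all of them. Let
\[
n':=\sum_{l\ge2}\xi_l+\sum_{l\ge2}\zeta_l,\qquad E':=\sum_{l\ge2}\xi_l^2-\sum_{l\ge2}\zeta_l^2 .
\]
These integers have the same parity. Choose $\zeta_1,\xi_1\in[Q,Q+\Delta)$ with
\[
\zeta_1+n'\equiv1,\qquad\xi_1+\zeta_1\equiv(E'-n'^2)/2\pmod\Delta .
\]
Put $n_*:=\xi_1+\zeta_1+n'$ and $E:=\xi_1^2-\zeta_1^2+E'$. Then
$E-n_*^2=E'-n'^2-2(\xi_1+\zeta_1)(\zeta_1+n')$ is divisible by $2\Delta$. Define
\begin{gather*}
\mu:=n_*-\Delta,\qquad K:=n_*+\frac{E-n_*^2}{2\Delta},\qquad K':=K-\Delta,\\
k^*:=\sum_{l=1}^Ne_{\xi_l}+e_{K'}-\sum_{l=1}^{N-1}e_{-\zeta_l}-e_\mu-e_K .
\end{gather*}
Direct substitution gives $\sum k_i^*=\sum ik_i^*=\sum i^2k_i^*=0$. Since $2Q\le n_*\le3Q$ and $E=o(Q^2)$, we have $-K\asymp QL^{1/4}$ and $|K'|=|K|+\Delta$. Thus $|k^*|=2N+2$, $k^*_j=\Lambda$, and the other nonzero entries of $k^*$ are $\pm1$. Moreover $\log(w_{K'}/w_K)\asymp\Delta|K|^{\nu-1}$, whence
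\begin{equation}\label{high}
|K|^\nu\ge L^{2+\nu/5},\qquad L^{5/4}\le\log(w_{K'}/w_K)\le L^{15/8}.
\end{equation}

Let $\cS$ be the support of $k^*$. Put $\cS_0:=\cS\setminus\{K,K'\}$ and $\cS_b:=\{i\in\cS:J<|i|\le2J\}$. Let $\cK$ be the set of $k\in\cN\setminus\Z k^*$ such that
\[
\pi(k)=0,\qquad|k|\le L^2,\qquad\sum_{i\notin\cS}|k_i|\le2,\qquad\sum_{i\in\cS_b}|k_i|\le BN .
\]
For $k\in\cK$ we have $m_3\le|K'|$, so all its indices are at most $L^C$ by Lemma \ref{count}(i). Since $\#\cS_b\le2N$ and $\#(\cS\setminus\cS_b)=6$,
\begin{equation}\label{cardK}
\#\cK\le L^C\,2^{2N}\binom{\lfloor BN\rfloor+2N}{2N}\le L^C2^{(B+4)N}.
\end{equation}

Finally write $\omega\cdot k^*=\Lambda V_j+\Sigma$. Let $\omega^0$ be obtained from $\omega$ by replacing $V_j$ with $-\Sigma/\Lambda$. Then $\omega^0$ does not depend on $V_j$, and $\omega^0\cdot k^*=0$.

\subsection{The coupling coefficient}
Let
\[
\fm:=v_{\xi_1}\cdots v_{\xi_N}v_{K'}\,\bar v_{-\zeta_1}\cdots\bar v_{-\zeta_{N-1}}\bar v_\mu ,
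\]
so that $\fm\bar v_K$ has harmonic $k^*$. Consider the monomials $\fn=v^\alpha\bar v^\beta$ dividing $\fm$ whose \emph{charge} $|\alpha|-|\beta|$ is $\pm1$. With the same sign, define the \emph{index} $n(\fn):=\pm\pi(\alpha-\beta)$ and the divisor
\[
\mathsf d_\fn:=\pm\,\omega^0\cdot(\alpha-\beta)-\omega^0_{n(\fn)} .
\]
We define numbers $U_\fn$ (for $\fn\ne\fm$) and $A_\fn$ by induction on the degree. In degree one, $U_\fn:=1$. In higher degree,
\begin{equation}\label{tree}
A_\fn:=\text{coefficient of $\fn$ in }f(U^+U^-)(U^++U^-),\qquad U_\fn:=-A_\fn/\mathsf d_\fn,
\end{equation}
where $U^\pm$ is the sum of the $U_{\fn'}\fn'$ of charge $\pm1$. Note that $A_\fn$ involves only the $U_{\fn'}$ with $\fn'\mid\fn$ and $\deg\fn'\le\deg\fn-2d$.

\begin{defn}
A candidate is \emph{regular} if
\[
\text{(R1) }|\Sigma|\le\tfrac14\Lambda j^{-q};\qquad\text{(R2) }|\omega^0\cdot k|\ge2\kappa\ \text{ on }\cK;\qquad\text{(R3) }|A_\fm|\ge e^{-N^2}.
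\]
\end{defn}

\begin{lemma}\label{regular}
Regularity does not depend on $V_j$, and it has probability at least $1-CN^{-1/3}$.
\end{lemma}
\begin{proof}
The first claim is clear. All indices of $\cS\setminus\{j\}$ exceed $j$ in modulus, so $\mathbb E\Sigma^2\le CNj^{-2q}$. Hence (R1) fails with probability at most $CN/\Lambda^2\le CN^{-1/3}$.

For $i\ne j$, the coefficient of $V_i$ in $\omega^0\cdot k$ is $k_i-k_jk_i^*/\Lambda\in\Lambda^{-1}\Z$. If $k\notin\Z k^*$, one of these is nonzero. In particular the divisors used in \eqref{tree} are almost surely nonzero. By \eqref{cardK}, (R2) fails with probability at most $L^C2^{(B+4)N}\kappa\le1/L$.

For (R3), set $\fm_{N'+1}:=\fm$ and
\[
\fm_i:=v_{\xi_1}\cdots v_{\xi_{di+1}}\bar v_{-\zeta_1}\cdots\bar v_{-\zeta_{di}},\qquad n_i:=n(\fm_i)\qquad(1\le i\le N').
\]
Then $\deg\fm_{i+1}=\deg\fm_i+2d$ and $2Q\le n_i\le3Q$. The choice of $\Delta$ gives $n_i\ne\mu$, so $n_i\notin\cS$.

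We claim that $\fm_i$ is the only monomial of index $n_i$ among those which divide $\fm_{i+1}$ and have degree at most $\deg\fm_i$. Let $\fn$ be such a monomial.
\begin{itemize}
\item Suppose $\fn$ contains neither $v_{K'}$ nor $\bar v_\mu$. For charge $-1$ its index is negative. For charge $+1$ its index is a sum of at most $di+1$ of the $\xi_l$ and at most $di$ of the $\zeta_l$. These sequences are positive and nonincreasing, so the sum equals $n_i$ only if $\fn=\fm_i$.
\item If $\fn$ contains $v_{K'}$, then $|n(\fn)|\ge|K'|-3Q>n_i$.
\item If $\fn$ contains $\bar v_\mu$ but not $v_{K'}$, then $i=N'$ and $n(\fn)\le\max\{\Delta,\mu\}$. This is less than $n_{N'}$, because $n_*-n_{N'}\le4dJ<\Delta$.
\end{itemize}

By the claim, the only quantity entering $A_{\fm_{i+1}}$ which depends on $V_{n_i}$ is $\mathsf d_{\fm_i}$. Moreover $U_{\fm_i}$ enters only through the term $f_d(U^+)^{d+1}(U^-)^d$, with all the other factors of degree one. Therefore
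\[
A_{\fm_{i+1}}=-\gamma_if_d\,\frac{A_{\fm_i}}{\mathsf d_{\fm_i}}+B_i ,
\]
where $\gamma_i$ is a positive integer, and $A_{\fm_i}$ and $B_i$ do not depend on $V_{n_i}$.

Condition on all the other variables, and suppose $A_{\fm_i}\ne0$. The inequality $|A_{\fm_{i+1}}|\le\epsilon|f_dA_{\fm_i}|$ confines $1/\mathsf d_{\fm_i}$ to an interval of length $2\epsilon$. Since $|\mathsf d_{\fm_i}|\le L^C$ and $\mathsf d_{\fm_i}=\mathrm{const}-V_{n_i}$, it has probability at most $\epsilon L^C$. Take $\epsilon=L^{-C'}$, with $C'$ so large that this is at most $L^{-3}$. As $A_{\fm_1}$ is a positive integer multiple of $f_d$, we get
\[
|A_\fm|\ge(|f_d|L^{-C'})^{N/d}\ge e^{-N^2}
\]
outside an event of probability at most $CL^{-2}$.
\end{proof}

\subsection{The resonant normal form}
Fix a regular candidate. For complex $|\tau|\le\sqrt\delta$ set $\omega^\tau:=\omega^0+\tau e_j/\Lambda$. Note that $\omega=\omega^\tau$ for $\tau=\omega\cdot k^*$. Let
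\[
\cG:=\cK\cup\{k\ne0:\ k\notin\cN\}.
\]
By (R1), (R2) and \eqref{kappa}, $|\omega^\tau\cdot k|\ge\kappa$ on $\cG$. Apply Proposition \ref{NF} to $D_{\omega^\tau}+P_f$ with $r=\kappa$ and $\lambda=1$. The resulting $P'$ satisfies
\begin{equation}\label{Pn}
\|P'\|_\kappa\le C\kappa^{2d},\qquad[P']_n\le C\kappa^{2d+2-2n}.
\end{equation}
Write its parts of harmonics $0$ and $k^*$ as
\[
Z(I;\tau)\qquad\text{and}\qquad\mathsf c(I;\tau)\,\fm\bar v_K=:b(v)\,v_{K'}\bar v_K .
\]
We write $\partial_i:=\partial/\partial I_i$.

For $|\gamma|=m$, the coefficient of $I^\gamma$ in $\partial_iZ$ is at most $(m+1)^2(m!/\gamma!)^2[P']_{m+1}$. In $\mathsf c$ it is at most $(m+N+1)^{2N+2}(m!/\gamma!)^2[P']_{m+N+1}$. Also $\sum_{|\gamma|=m}(m!/\gamma!)^2|I^\gamma|\le y^{2m}$, where $y:=\sum|I_i|^{1/2}$. So, for $y\le\delta^{1/4}$,
\begin{equation}\label{Zc}
|\partial_iZ-\partial_iZ^{(d+1)}|\le C\kappa^{-2}y^{2d+2},\qquad|\mathsf c|\le C(N+1)^{2N+2}\kappa^{-2N}\le e^G .
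\end{equation}
Here, by Proposition \ref{NF}(ii), the lowest order part of $Z$ is
\[
Z^{(d+1)}=-\frac{f_d}{d+1}\sum_{|\gamma|=d+1}\Big(\frac{(d+1)!}{\gamma!}\Big)^2I^\gamma .
\]
On the complexified $\ell^1$ ball of radius $\delta^{1/4}$ we thus have $|\partial_iZ|\le C\delta^{1/2}$ and $|b|\le e^G\delta^{N/2}\le\delta^{N/5}$. By Cauchy's estimate,
\begin{equation}\label{Lip}
\partial_iZ\text{ and }b\text{ are $1$-Lipschitz functions of $v$ on }\{\|v\|_{\ell^1}\le\tfrac12\delta^{1/4}\}.
\end{equation}

\begin{lemma}\label{cA}
$\mathsf c(0;0)=-A_\fm$.
\end{lemma}
\begin{proof}
Take $\tau=0$. The components of $\Psi$ satisfy the formal identity
\[
\im\{D_{\omega^0}+P',\Psi_n\}=\omega_n^0\Psi_n-\big(f(|u|^2)u\big)_n\circ\Psi .
\]
A monomial of charge $1$ can occur in $\Psi_n$ only if its index is $n$. Sum over $n$, and compare the coefficients of a monomial $\fn\mid\fm$ of charge $1$. For charge $-1$, use the conjugate identity.

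A contribution of $P'$ requires a monomial $\fn'v_i$ or $\fn'\bar v_i$ of $P'$, with $\fn'\mid\fn$ and $\deg\fn'\ge3$. Its harmonic $k$ is nonzero, because $\fn'$ contains no action. It has $|k|\le2N+2$ and at most one index outside $\cS$. So $k\in\cG$ or $k=\pm k^*$. Proposition \ref{NF}(ii) excludes the first possibility. The second forces $\fn'=\fn=\fm$, and the monomial is $\fm\bar v_K$.

Hence the coefficients of the $\fn\ne\fm$ in $\sum\Psi_n$ and $\sum\bar\Psi_n$ obey the recursion \eqref{tree}. For $\fn=\fm$ we have $\mathsf d_\fm=\omega^0\cdot k^*=0$, and the identity reads $\mathsf c(0;0)=-A_\fm$.
\end{proof}

We now choose the actions. Let $I_i^*:=\delta^2L^{-3}w_i^{-2}$ for $i\in\cS_0$, and $I_i^*:=0$ otherwise. Then $I_j^*=\delta^{2+o(1)}$. Since $w_i\ge e^{\sqrt L}w_j$ for $|i|>J$, we have $\sum_{i\ne j}\sqrt{I_i^*}\le L^{-3}\sqrt{I_j^*}$. Put
\[
\tau_0:=d\Lambda f_d(I_j^*)^d,\qquad W:=-\tau_0\,[\tfrac23,\tfrac56].
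\]

\begin{lemma}[Tuning]\label{tune}
For a regular candidate there is a set $W'\subset W$, independent of $V_j$, with $|W'|\ge(1-C\delta^{1/6})|W|$ and with the following property. If $\tau=\omega\cdot k^*\in W'$, then for some $z\in[\frac12,1]$
\[
\big(\omega+\nabla Z(zI^*;\tau)\big)\cdot k^*=0,\qquad|\mathsf c(zI^*;\tau)|\ge e^{-2G}.
\]
\end{lemma}
\begin{proof}
At the point $I_je_j$ we have $\partial_jZ^{(d+1)}=-f_dI_j^d$, and $\partial_iZ^{(d+1)}=-(d+1)f_dI_j^d$ for $i\ne j$. Since $\sum_{i\ne j}k_i^*=-\Lambda$, \eqref{Zc} and \eqref{kappa} give
\[
k^*\cdot\nabla Z(zI^*;\tau)=\tau_0z^d\big(1+O(L^{-1})\big)\qquad\text{for complex }|z|\le1/\delta,\ |\tau|\le\sqrt\delta .
\]
This is smaller than $\sqrt\delta$ in modulus. By Rouch\'e's theorem, the equation $\tau+k^*\cdot\nabla Z(zI^*;\tau)=0$ has a unique solution
\[
\tau(z)=-\tau_0z^d\big(1+O(L^{-1})\big).
\]
It is holomorphic in $z$ and real for real $z$. Hence $\tau([\frac12,1])\supset W$, and $|\tau'|\le C|\tau_0|$ on $[0,1]$.

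The function $g(z):=\mathsf c(zI^*;\tau(z))$ is holomorphic and bounded by $e^G$ for $|z|<1/\delta$. By Lemma \ref{cA} and (R3), $|g(0)|\ge e^{-G}$. Let $g_m$ be its Taylor polynomial of degree $m=\lceil5G/L\rceil$, so that $|g-g_m|\le e^{-4G}$ on $[0,1]$.

Let $\mathcal B:=\{z\in[0,1]:|g(z)|\le e^{-2G}\}$. The Remez inequality \cite[Section 5.1]{BE} states that $\sup_{[0,1]}|g_m|\le(4/|\mathcal B|)^m\sup_{\mathcal B}|g_m|$. Thus $e^{-G}\le2(4/|\mathcal B|)^me^{-2G}$, and $|\mathcal B|\le4\delta^{1/6}$. Take $W':=W\setminus\tau(\mathcal B)$.
\end{proof}

\subsection{Existence of a resonance}
Call a candidate \emph{good} if it is regular and $\omega\cdot k^*\in W'$.

\begin{lemma}\label{exist}
With probability at least $1-CN^{-1/4}$, some candidate is good.
\end{lemma}
\begin{proof}
Given the other variables, $\omega\cdot k^*$ is uniform on an interval of length $\Lambda j^{-q}$ centered at $\Sigma$. Under (R1) this interval contains $W$. Put $\mathsf p:=|W|j^q/\Lambda\ge\delta^{2d+o(1)}$. By Lemmas \ref{regular} and \ref{tune}, the probability of being good lies between $(1-CN^{-1/3})\mathsf p$ and $\mathsf p$.

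Consider two distinct candidates, and mark the objects of the second by a tilde. If $j\ne\tilde j$, neither $\Sigma$ nor $\tilde\Sigma$ involves $V_j$ or $V_{\tilde j}$. So both are good with probability at most $\mathsf p\tilde{\mathsf p}$.

If $j=\tilde j$, being both good implies $|\omega\cdot(k^*-\tilde k^*)|\le|W|$. This condition does not involve $V_j$, and it involves some $V_i$ with $|i|\le2J$ with coefficient $\pm1$. So both are good with probability at most
\[
\mathsf p\cdot2|W|(2J)^q\le C\Lambda(\log L)^q\,\mathsf p^2 .
\]
Such pairs form a fraction at most $1/J_0$ of all pairs.

Let $X$ be the sum of $1/\mathsf p$ over the good candidates. Then $\mathbb EX\ge(1-CN^{-1/3})\mathcal M$ and, by \eqref{number},
\[
\mathbb EX^2\le\mathcal M^2\Big(1+\frac{C\Lambda(\log L)^q}{J_0}+\frac1{\mathcal M\min\mathsf p}\Big)\le\mathcal M^2(1+N^{-1/4}).
\]
We conclude by the inequality $\mathbb P(X>0)\ge(\mathbb EX)^2/\mathbb EX^2$.
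\end{proof}

\subsection{The escaping orbit}\label{escape}
Fix a good candidate. Let $z$ be given by Lemma \ref{tune}, and drop $\tau$ from the notation. Set
\[
I^0:=zI^*,\qquad\Omega:=\omega+\nabla Z(I^0),\qquad v_i^0(t):=\sqrt{I_i^0}\,e^{-\im\Omega_it}.
\]
Since $\Omega\cdot k^*=0$, we have $b(v^0(t))=b_0e^{-\im(\Omega_K-\Omega_{K'})t}$ for a constant $b_0$. Define $T_*:=\pi/(2|b_0|)\ge1$.

We have $\sum_{\cS_0}|k_i^*|=2N$ and $\sum_{\cS_0}|k_i^*|\log w_i\le CNJ^\nu$. So Lemma \ref{tune} and \eqref{kappa} give
\begin{equation}\label{time}
\log T_*\le2NL+2G+C_1NJ^\nu\le C_2\cE,\qquad w_i\le e^{C_2\cE}\quad(i\in\cS_0).
\end{equation}
The constants $C_1$ and $C_2\ge1$ depend only on the weight, and not on $B$ or $M$. We now fix
\[
B:=2+11C_2/\min\{\tfrac12,c_0\},\qquad\eps:=e^{-10C_2\cE}\le T_*^{-10}.
\]

The orbit will be controlled in a slightly weaker norm. Let $\tilde w$ be the weight with parameters $(\vartheta a,\vartheta s)$, where $\vartheta\in[\frac12,1]$ is chosen so that $\tilde w_{K'}=w_K$. This is possible by \eqref{high}. Let $v$ be the orbit of $D_\omega+P'$ in $\mathtt h_{\tilde w}$ with
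\[
v(0)=v^0(0)+\frac\delta{2w_K}\,e_K .
\]
Then $u:=\Psi(v)$ solves \eqref{NLS}, and $|u(0)|_w\le\delta$. We work on a time interval $[0,t_1]\subset[0,T_*]$ on which $|v|_{\tilde w}\le\delta$.

\smallskip\noindent\emph{Step 1: the remainder.} Write
\[
P'=Z+Y+R_1+R_2,\qquad Y:=2\operatorname{Re}\big(b(v)v_{K'}\bar v_K\big),
\]
where $R_1$ contains the harmonics with $\sum_{i\notin\cS}|k_i|\ge3$. The part of $R_2$ in $\cG$ has norm at most $2^{-\ell}$. Any other harmonic of $R_2$ lies in $\cN$ and is of one of three kinds:
\begin{itemize}
\item $|k|>L^2$;
\item $\sum_{\cS_b}|k_i|>BN$, so that $|k|>BN$ and $h(k)\ge(BN-2)J^\nu$;
\item $k=mk^*$ with $|m|\ge2$, so that $h(k)\ge|K|^\nu$.
\end{itemize}
By Lemma \ref{vf}, \eqref{kappa} and \eqref{Pn}, the terms with $|k|\ge m$ and $h(k)\ge E$ contribute at most $\delta^{(m-2)/2}e^{-c_0E}$ to the vector field. The choice of $B$ and \eqref{high} then give $|X_{R_2}(v)|_{\tilde w}\le\eps$.

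Let $v^\perp$ be the restriction of $v$ to $\Z\setminus\cS$. Each monomial of $X_{R_1}$ has at least two factors in $v^\perp$. So Lemma \ref{vf} and \eqref{Pn} give $|X_{R_1}(v)|_{\tilde w}\le|v^\perp|^2_{\tilde w}$.

The field of $D_\omega+Z+Y$ preserves $|v_i|$ for $i\notin\cS$. Hence $|v^\perp|_{\tilde w}$ starts from $0$ and grows at speed at most $|v^\perp|_{\tilde w}^2+\eps$. It follows that
\[
|v^\perp|_{\tilde w}\le2\eps T_*,\qquad|X_{R_1+R_2}(v)|_{\tilde w}\le2\eps .
\]

\noindent\emph{Step 2: the moderate modes.} By \eqref{high}, $|v_K|,|v_{K'}|\le1/\tilde w_K\le\eps$. With \eqref{Lip} this gives
\[
\im\dot v_i=\big(\omega_i+\partial_iZ(I)\big)v_i+O(\eps)\qquad(i\in\cS_0).
\]
Since $\partial_iZ$ is real, $|v_i|=\sqrt{I_i^0}+O(\eps T_*)$. Apply \eqref{Lip} to the sequences of moduli of $v$ and $v^0$. We get $\omega_i+\partial_iZ(I)=\Omega_i+O(L\eps T_*)$ for every $i\in\Z$. Integrating the equation above once more,
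\[
\|v(t)-v^0(t)\|_{\ell^1}\le CL^2\eps T_*^2 .
\]

\noindent\emph{Step 3: the two high modes.} Let $\psi:=\tilde w_Kv_Ke^{\im\Omega_Kt}$ and $\psi':=\tilde w_Kv_{K'}e^{\im\Omega_{K'}t}$. Both are at most $1$ in modulus. By Steps 1 and 2 and \eqref{Lip},
\[
\im\dot\psi=b_0\psi'+O(L^2\eps T_*^2),\qquad\im\dot\psi'=\bar b_0\psi+O(L^2\eps T_*^2).
\]
Initially $\psi'=0$ and $\psi=\psi_0:=\delta\tilde w_K/(2\tilde w_{K'})$. By \eqref{high}, $e^{-\cE}\le\psi_0=o(\delta)$. The linear system is unitary, and $L^2\eps T_*^3=o(\psi_0)$. Therefore
\[
\tilde w_K|v_K(t)|=o(\delta),\qquad\tilde w_{K'}|v_{K'}(t)|=\tfrac\delta2\,\sin(|b_0|t)+o(\delta).
\]
By Steps 1 and 2 and \eqref{time}, all the other modes together have $\tilde w$ norm $o(\delta)$. So $|v|_{\tilde w}\le\frac23\delta$ on $[0,t_1]$, and by continuity we may take $t_1=T_*$.

Proposition \ref{NF}(iii) now gives $\tilde w_{K'}|u_{K'}(T_*)|\ge\delta/4$. Since $\tilde w_{K'}=w_K$, \eqref{high} yields
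\[
|u(T_*)|_w\ge\frac{w_{K'}}{w_K}\,\frac\delta4\ge\frac1\delta .
\]

\noindent\emph{Conclusion.} In case $\AN$, \eqref{time} gives $\log T_*=O(L^2)$. In case $\GE$ we have $G=o(NL)$ and $J^\theta=o(L)$, so
\[
\log T_*\le(2+o(1))NL=(1+\eta+o(1))\frac{2d\theta}{1-\theta}\frac{L^2}{\log L}.
\]
The failure probabilities in Lemma \ref{exist} are summable along $L_i:=i^5$. So, almost surely, the construction succeeds at $L_i$ for all large $i$. If $L_{i-1}<L\le L_i$, the orbit built at $L_i$ serves for $\delta=e^{-L}$, and $L_i/L\to1$. In case $\GE$ we finally let $\eta\to0$ along a sequence. This proves Theorem \ref{inst}.

By uniqueness and local well-posedness, these orbits leave a fixed ball of $\mathtt h_w$ before time $T_*$. Together with Theorem \ref{stab}, this proves Corollary \ref{main}.\qed

\appendix

\section{Proofs of the properties of the norms}\label{appA}

\subsection{Proof of Lemma \ref{vf}}
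Let $\phi(j):=a|j|+s|j|^\theta$, so that $w_j\asymp\jap j^pe^{\phi(j)}$. Fix $\sigma'\in(a,\sigma)$. For a monomial $u^\alpha\bar u^\beta$ of harmonic $k$, and an index $j$ occurring in it, put $\pi=\pi(k)$ and
\[
\Gamma:=\sum_i(\alpha_i+\beta_i)\phi(i)-2\phi(j)+\sigma'|\pi| .
\]
Subadditivity of $\phi$ gives $\Gamma\ge\sigma'|\pi|-\phi(\pi)\ge-C$. We claim that
\begin{equation}\label{gain}
\Gamma\ge c_0h(k)-C|k|\qquad\text{if }k\in\cN .
\end{equation}
If $\alpha_j\beta_j\ne0$, then $\Gamma\ge\sum_l\phi(m_l)+\sigma'|\pi|$ and the claim is clear. Otherwise $|j|\le m_1$, and
\[
\Gamma\ge\sum_{l\ge2}\phi(m_l)-\phi(m_1)+\sigma'|\pi| .
\]

We treat the two parts of $\phi$ separately. For the first we argue as in \cite{Bo05}. We have $m_1\le\sum_{l\ge2}m_l+|\pi|$, and $(x+y)^\theta\le x^\theta+\theta y^\theta$ for $0\le y\le x$. Hence
\[
\sum_{l\ge2}m_l^\theta-m_1^\theta\ge(1-\theta)\sum_{l\ge3}m_l^\theta-|\pi|^\theta .
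\]
For the linear part we use the resonance condition. With $m:=\sum_{l\ge3}m_l$, it gives
\[
m_1^2\le m_2^2+m_2m+|k|\le(m_2+m/2)^2+|k| ,
\]
and so $\sum_{l\ge2}m_l-m_1\ge m/2-|k|$. Multiplying these two estimates by $s$ and $a$ and adding them, we obtain \eqref{gain}.

Now let $j_1,\dots,j_{2n-1}$ be the other indices of the monomial. Then
\[
w_j\le C(2n)^pe^{-\Gamma}\jap\pi^pe^{\sigma'|\pi|}\,\max_l\jap{j_l}^p\prod_le^{\phi(j_l)} .
\]
For fixed $\pi$, the sum defining $(X_P)_j$ is bounded by a convolution. Apply Young's inequality, with the factor of largest index in $\ell^2$ and the others in $\ell^1$. Since $p>1/2$, we have $\|e^\phi u\|_{\ell^1}\le C|u|_w$. Summing over $\pi$, we find that the multilinear map has norm at most $C^ne^{-\inf\Gamma}[P]_n$. As $|k|\le2n$ and $n\ge2$, the lemma follows. All constants are uniform in $\vartheta$.\qed

\subsection{Proof of Lemma \ref{br}}
Let $S$ and $P$ be homogeneous of degrees $2n$ and $2n'$. Before symmetrization, a coefficient of $\{S,P\}$ consists of two sums over the contracted index. Each term is $nn'$ times a coefficient of $S$ times a coefficient of $P$. The contracted index is determined by the momentum of the monomial of $S$. Harmonics add, so $\lambda^{|k|}$ and $e^{\sigma|\pi(k)|}$ are submultiplicative. Symmetrization does not increase the suprema. Thus
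\[
[\{S,P\}]_{n+n'-1,\lambda}\le2nn'[S]_{n,\lambda}[P]_{n',\lambda}.
\]
Since $ne^{-\varsigma(2n-2)}\le1/(e\varsigma)$ for $n\ge2$, general $S$ and $P$ satisfy
\[
\|\{S,P\}\|_{re^{-\varsigma},\lambda}\le\frac2{e\varsigma}\|S\|_{r,\lambda}\|P\|_{r,\lambda}.
\]
Apply this $m$ times with $\varsigma/m$ in place of $\varsigma$, and use $(m/e)^m\le m!$.\qed

\section{Small divisor estimates}\label{appB}

\begin{proof}[Proof of Lemma \ref{count}]
(i) Consider the two largest indices of $k$, with their signs in $k$. If the signs agree, or if $m_1>m_2$, these two indices contribute at least $m_1$ in modulus to $\sum k_jj^2$. So $m_1\le|k|+\sum_{l\ge3}m_l^2$. Otherwise the indices are $j$ and $-j$ with opposite signs, and $2m_1\le|\pi(k)|+\sum_{l\ge3}m_l$.

(ii) By (i) there are at most $L^C$ choices for the two largest signed indices. The others form a multiset of at most $n$ signed indices with $\sum m_l^\nu\le L^2$. Put $\beta:=n/L^2$ and $x:=\frac12n\beta^{1/\nu}\le\frac12$. The number of such multisets is at most
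\[
x^{-n}e^{\beta L^2}\prod_{j\in\Z}\big(1-xe^{-\beta|j|^\nu}\big)^{-2}\le x^{-n}\exp\big(n+Cx\beta^{-1/\nu}\big)\le(C/x)^n .
\]

(iii) We have $\prod_j(1+k_j^2\jap j^{2+q})\le3^n\prod_l\jap{m_l}^{2+q}$. The first two factors are at most $L^C$ by (i). By the inequality of arithmetic and geometric means, $\prod_{l\ge3}\jap{m_l}^\nu\le(1+L^2/n)^n$.
\end{proof}

\end{document}
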